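\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
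\newcommand{\wt}{\widetilde}

\title[Discrete dynamical Liouville]{Discrete dynamical Liouville:\\ flips on the sphere relax within $n^{7/4+o(1)}$ steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The standard local dynamics of two-dimensional quantum gravity is the flip walk: choose a uniform edge in a triangulation of the sphere with $n$ vertices, and replace it by the other diagonal. We prove that its relaxation time is at most $n^{7/4+o(1)}$. In particular its mixing time is polynomial, which settles a conjecture of Budzinski. The exponent is smaller than the diffusive value $2$, so the whole random surface is renewed long before each edge has been flipped $n$ times. The proof puts lengths on the dual edges and encodes the resulting metric graph by its cut locus. Its main ingredient is a Poincar\'e inequality for labelled trees in which the gradient is measured on antichains. We obtain this inequality from a compactness argument and a multiscale trace estimate on the walls where the cut locus jumps.
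\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the speed at which local moves bring a random surface to equilibrium. We first explain how the question arises in Liouville quantum gravity, and then state the results.

\subsection{Liouville quantum gravity and its dynamics}
In \cite{Gar}, Garban introduced an SPDE designed to preserve the Liouville measure. His motivation was the conjecture of Duplantier and Sheffield \cite{DS} that this measure describes large random planar maps. Two parts of this picture are now well developed.
\begin{enumerate}
\item \textbf{Continuum dynamics.} The equation has been solved on closed surfaces in a larger range of parameters \cite{ORTW}, and its massive version on the torus for all $\gamma<2$ \cite{HKK}. An intrinsic variant, the stochastic Ricci flow, is constructed in \cite{DuS}.
\item \textbf{Planar maps at equilibrium.} Convergence to Liouville quantum gravity is known for uniform triangulations under the Cardy embedding \cite{HS}. Recent preprints treat the Riemann uniformization of other models \cite{HY,OAI1}.
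\end{enumerate}
Far less is known about dynamics on the maps themselves. For the most classical one, even a polynomial bound on the time needed to reach equilibrium has, to our knowledge, remained open.

\subsection{The Markov chain under study}
Let $\cT_n$ be the set of triangulations of the sphere with $n$ vertices and an oriented root edge. Loops and multiple edges are allowed. To \textbf{flip} an edge is to erase it and draw the other diagonal of the resulting quadrilateral. Nothing happens if the edge has the same triangle on both sides, and a flipped root edge receives a uniform orientation. At each step, the \textbf{flip walk} flips one of the $3n-6$ edges, chosen uniformly. It is reversible for the uniform measure, and it has been used to simulate quantum gravity since \cite{KKM}. The closest earlier results are the following.
\begin{enumerate}
\item \textbf{Triangulations of the sphere.} Budzinski \cite{Bud} proved that the mixing time is at least $cn^{5/4}$, and conjectured that it is polynomial.
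\item \textbf{Quadrangulations.} Caraceni and Stauffer \cite{CS} proved that the analogous chain has relaxation time between $cn^{5/4}$ and $Cn^{11/2}$. See \cite{Car} for edge rotations on general maps.
\item \textbf{Triangulations of a convex polygon.} McShine and Tetali \cite{MT} proved a polynomial bound. It was improved to $n^{3+o(1)}$ in \cite{EF}, and recently to $n^{2+o(1)}$ in \cite{AFST}.
\end{enumerate}

\subsection{Twists and the exponent $7/4$}
Here is the heuristic behind the proof. Seen from a base point, a random map has geodesics of length $n^{1/4}$, and its cut locus is a tree with branches of length $n^{1/2}$. Each point of the cut locus determines a region bounded by two geodesics. One can \emph{twist} the map by sliding this region one unit along its boundary. A twist costs about $n^{1/4}$ flips, and a given edge takes part in at most about $n^{1/2}$ twists. So twists should randomize all distances after $n^{3/4}$ flips per edge.

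The difficulty is that twists preserve the cut locus, which has to be randomized as well. The cut locus changes macroscopically only on rare \emph{walls}, where a tie between two geodesics makes a large subtree jump. We will show that these walls can be reached at essentially no extra cost.

\subsection{Main results}
Let $t_{\mathrm{rel}}(n)$ be the inverse of the absolute spectral gap of the flip walk on $\cT_n$. Let $t_{\mathrm{mix}}(n)$ be its total variation mixing time from the worst starting point.

\begin{theorem}\label{th.main}
For every $\eps>0$ and all large $n$,
\[
t_{\mathrm{rel}}(n)\le n^{7/4+\eps}.
\]
\end{theorem}

Since $\log|\cT_n|=O(n)$, the usual spectral bounds \cite[Chapter 12]{LP} give two corollaries.

\begin{corollary}[Budzinski's conjecture]\label{c.mix}
We have $t_{\mathrm{mix}}(n)\le n^{11/4+o(1)}$. From an initial law with density at most $\exp(n^{o(1)})$, the walk mixes within $n^{7/4+o(1)}$ steps.
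\end{corollary}

\begin{corollary}\label{c.dec}
Let $(T_s)_{s\ge0}$ be the stationary walk in which each edge flips at rate one. For every $\eps>0$, all large $n$ and all functions $F,G$ on $\cT_n$,
\[
|\mathrm{Cov}(F(T_0),G(T_s))|\le \exp(-sn^{-3/4-\eps})\sqrt{\Var F\,\Var G}.
\]
\end{corollary}

\begin{remark}
Several tools are borrowed. Metric cubic maps glued along flips form the cell complex used by Kontsevich \cite{Kon}. Our encoding is a version of the Cori--Vauquelin--Schaeffer bijection \cite{Sch,Mie09}, for the weighted cubic maps studied by Ambj{\o}rn and Budd \cite{AB}. Sliding along geodesics is familiar from \cite{Bet}, and labelled trees were used to bound a flip chain in \cite{CS}. The martingale decomposition below is in the tradition of \cite{LY}. The main new ingredient is Theorem \ref{th.tree}.
\end{remark}

Section \ref{s.red} proves Theorem \ref{th.main} assuming an inequality on trees, which is established in Sections \ref{s.local}--\ref{s.wall}. Elementary estimates on random trees are collected in Appendix \ref{a.est}.

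\section{From flips to trees}\label{s.red}

Fix a small $\eps>0$. Constants $c,C$ may change from line to line.

\subsection{Cubic maps with a leg}
The dual of a triangulation in $\cT_n$ is a cubic map with $n$ faces. We record the root by grafting a \emph{leg}, that is, a pendant edge, on the right of the root edge. For a uniform cubic map $G$ with $n$ faces and one leg, put
\[
\cE(F):=\E\sum_e\bigl(F(G^e)-F(G)\bigr)^2 ,
\]
where $e$ runs over the edges other than the leg and $G^e$ is the result of the dual flip. If $e$ is a loop then $G^e=G$.

\begin{lemma}\label{l.leg}
Theorem \ref{th.main} follows from the inequality $\Var F\le n^{3/4+o(1)}\cE(F)$.
\end{lemma}

\begin{proof}
A flip away from the leg is a step of the flip walk. A flip next to the leg moves the root to an adjacent edge. We claim that this can be done by a bounded number of nearby steps of the flip walk.

If two edges $e,e'$ form a path with three distinct vertices, then five alternating flips exchange them (the pentagon relation), and the root can end with either orientation. If $e,e'$ are parallel, pass through a third edge adjacent to both. If $e$ is a loop and $e'$ is its neighbour, flip $e'$ to make them parallel, move the root, and flip $e'$ back. This also lets us reverse the root on a loop. Each transition is used by a bounded number of these paths, so $\cE$ is at most $Cn$ times the Dirichlet form of the flip walk.

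It remains to consider the bottom of the spectrum. A pentagon relation away from the root gives a closed path $T_0,\dots,T_5=T_0$ through any triangulation, and $2F(T_0)=\sum_{i=0}^4(-1)^i(F(T_i)+F(T_{i+1}))$. By Cauchy--Schwarz, all eigenvalues are at least $-1+c/n$.
\end{proof}

\subsection{Smoothing out the flips}
Give the edges of $G$ independent standard exponential lengths $\ell_e$, except that one uniformly chosen edge receives the sum of two such variables. Write $\partial_e=\partial/\partial\ell_e$, and let $F^L$ be the truncation of $F$ to $[-L,L]$.

\begin{lemma}\label{l.smooth}
For large $n$ there is an averaging operator $F\mapsto\wt F(G,\ell)$ with the following properties.
\begin{enumerate}
\item $\E\wt F=\E F$ and $|\partial_e\wt F|\le2n^\eps\|F\|_\infty$. If $\ell_e=0$ then $\wt F(G,\ell)=\wt F(G^e,\ell)$.
\item For each $F$ there are functions $\Theta_e(G,\ell)$ such that $(\partial_e\wt{F^L})^2\le\Theta_e$ for all $L\le\infty$, and
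\[
\E(F-\wt F)^2+\E\sum_e\Theta_e\le Cn^{2\eps}\cE(F)+n^{-2}\E F^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Label the half-edges. Flipping $e$ by a quarter turn is then a bijection of the set of labelled maps. For a set $A$ of edges, let $F_A$ be the average of $F$ over the orbit under the flips of edges of $A$. Put $\eta=n^{-\eps}$. Include each edge other than the leg in $A$ independently with probability $(1-\ell_e/\eta)_+$, and let $\wt F$ be the expectation of $F_A$. Item (1) is clear.

The partition of $A$ into connected clusters is constant along an orbit, and the orbit is a product over the clusters. The orbit of a cluster $S$ with $k$ edges has at most $N_k=(3k+3)!$ elements. The squared oscillation of $F$ on it is therefore at most $N_k^2$ times the orbit average of $D_S:=\sum_{e\in S}(F(G^e)-F(G))^2$. Let $S$ be the cluster of $e$ in $A\cup e$. Then
\[
(F_{A\cup e}-F_{A\setminus e})^2\le
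\begin{cases}
N_{|S|}^2\,(D_S)_{A\cup e}&\text{if }|S|\le\eta^{-1/20},\\
2(F^2)_{A\cup e}+2(F^2)_{A\setminus e}&\text{otherwise.}
\end{cases}
\]
The right side can only decrease when $F$ is truncated. Let $\Theta_e$ be $\eta^{-2}$ times its expectation over $A$.

Each edge lies in at most $C^k$ connected sets of $k$ edges. Such a set equals $S$ with probability at most $\eta^{k-1}$. The sum of $kC^k\eta^{k-1}N_k^2$ over $k\le\eta^{-1/20}$ is bounded, and larger clusters have superpolynomially small probability, uniformly in $G$. Orbit averages preserve the uniform measure, so this bounds $\E\sum\Theta_e$. Finally, the Efron--Stein inequality over the clusters gives $\E(F-F_A)^2\le\E\sum\Theta_e$.
\end{proof}

\subsection{Encoding by the cut locus}
Our \emph{trees} are planted plane trees, defined recursively.
\begin{itemize}
\item A \emph{down tree} is a down segment, followed either by a \emph{leaf}, or by a \emph{node} carrying a down tree and an up tree in either order.
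\item An \emph{up tree} is an up segment, followed either by a node carrying two up trees, or by a \emph{peak} carrying a down tree.
\end{itemize}
Each segment $u$ has a length $x_u>0$. The \emph{height} is zero at the root. Moving away from the root, it decreases at unit speed on down segments and increases at unit speed on up segments. A \emph{branch} is a path starting at the root. The \emph{size} $|t|$ is the number of leaves.

With weight $g$ per leaf, the generating functions satisfy $D=g+2DU$ and $U=U^2+D$, so that $D=g(1-4D)^{-1/2}$. We fix the critical values
\begin{equation}\label{e.crit}
g=\frac1{6\sqrt3},\qquad D=\frac16,\qquad 1-2U=\frac1{\sqrt3}.
\end{equation}
The measure $\B$ gives each tree the weight $g^{|t|}\prod_ue^{-x_u}dx_u$. A \emph{uniform} element of a family of trees of given size is a sample of $\B$ restricted to the family and normalized.

The \emph{contour} records the height as one walks around the tree. It has two local maxima for each peak. It has one local minimum, or \emph{valley}, for each leaf and each node.

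Let $t$ be a down tree of size $n$. View its contour cyclically, with the root as one more maximum. Identify two times if they have the same height and the contour stays above that height on one of the arcs between them. This produces a plane binary tree $\tau$, planted at the lowest valley, which we call the \emph{source}. Its branch points are the other valleys and its tips are the maxima. For each peak, join its two tips into a single edge. These pairs do not cross, so we get a planar metric cubic map with two legs, ending at the root and at the source.

\begin{lemma}\label{l.bij}
If $t$ is uniform, this is a uniform cubic map with $n$ faces and two distinguished legs, with independent standard exponential lengths. Erasing the source leg gives the law of $(G,\ell)$ above.
\end{lemma}

\begin{proof}
We describe the inverse for generic lengths. The distance from the source is monotone on an edge, or has one interior maximum there. Cutting at these maxima gives $\tau$. We thus recover the contour and a non-crossing pairing of its maxima. Each region cut out by the pairing is a face of the map, along which the contour forms a closed zigzag. Glue each zigzag into a tree by the rule used for $\tau$, and join these trees at the paired maxima. This gives $t$.

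The heights of the valleys and peaks are unimodular linear coordinates for $(x_u)$. An uncut edge has length equal to a difference of two heights. A cut edge has length twice the height of a peak minus the heights of two valleys. So the Jacobian is always $2^{n-1}$. In both descriptions the total length is half the variation of the contour. This proves the first claim. The second holds because the source leg is grafted on a uniform side of a uniform edge.
\end{proof}

\subsection{A Poincar\'e inequality on trees}
We need two kinds of incomplete trees.

A \textbf{block} is a down tree in which some peaks carry a \emph{hole} instead of a down tree. Holes have weight one and are numbered in planar order.

A \textbf{piece} is an up or down tree in which at most one segment, the \emph{stump}, is followed by nothing. It is \emph{flat} if it has a stump and there is no peak on the branch leading to it. The \emph{class} of a piece records the types of the first segment and of the stump, the size, and whether the piece is flat. For a flat piece it also records the number of peaks on the left of that branch.

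\begin{definition}\label{d.adm}
A function on trees, blocks or pieces is \textbf{admissible} if it is bounded, is Lipschitz in the lengths on each closed orthant, and satisfies three gluing rules.
\begin{itemize}
\item[(G1)] If a segment between two nodes has length zero, both planar resolutions of the four-valent point give the same value.
\item[(G2)] If a segment between a node and a leaf has length zero, the value does not depend on the side on which it is attached.
\item[(G3)] Let $s<s'$ be contour times at the same height. Suppose that between them the contour is strictly higher and visits no hole or stump. Let $\hat B$ be an up tree made of a segment of length zero, a peak, and anything beyond the peak. Then grafting $\hat B$ at $s$ or at $s'$ gives the same value.
\end{itemize}
\end{definition}

The walls mentioned in the introduction are the facets in (G3). If we freeze everything outside a sub-block or sub-piece, an admissible function remains admissible.

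\begin{lemma}\label{l.adm}
As a function of $t$, $\wt F$ is admissible.
\end{lemma}

\begin{proof}
When the heights of two valleys cross, the map is unchanged, or an edge of length zero is flipped, or the source leg is displaced. In all cases $\wt F$ is continuous, by Lemma \ref{l.smooth}. Away from such crossings, the edge lengths are linear in the heights. This gives the Lipschitz property. It also gives (G1) and (G2), where both trees have the same contour and the same pairing.

In (G3), the contour on $[s,s']$ codes a subtree of $\tau$. In the two cases it is attached to one or the other tip of the new peak. These tips are identified in the map, and the subtree lies on the side opposite to $B$ in both cases. So the two metric maps coincide.
\end{proof}

An \emph{antichain} is a set of segments no two of which lie on a common branch. Write $\partial_u=\partial/\partial x_u$ and
\[
\Gamma(F):=\max_{A\text{ antichain}}\ \sum_{u\in A}(\partial_uF)^2 .
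\]

\begin{theorem}\label{th.tree}
Let $\theta>1/2$ and $p>1$. There is $C$ such that, for every $m$ and every admissible function $F$ of a uniform block of size $m$ with $k\le3$ holes,
\[
\Var F\le Cm^\theta\,\|\Gamma(F)\|_p .
\]
\end{theorem}

\begin{corollary}\label{c.piece}
Let $p>1$ and $A>0$. For large $n$, every admissible function $F$ of a uniform piece in a class with $a\le n$ nodes satisfies
\[
\Var F\le n^{2\eps}(a+1)^{1/2}\|\Gamma(F)\|_p+n^{-A}\|F\|_\infty^2 .
\]
\end{corollary}

Both proofs are postponed to the next sections.

\subsection{Proof of Theorem \ref{th.main}}
A valley in an interval of the contour is a \emph{record} if it is lower than all the valleys between it and one of the ends of the interval. Call a tree \textbf{good} if:
\begin{itemize}
\item[(a)] every interval of its contour has at most $n^{1/4+2\eps}$ records;
\item[(b)] every branch has at most $n^{1/2+\eps}$ segments, and the sizes $s_i$ of the subtrees hanging off it satisfy $\sum_i\min(s_i,M)\le n^{1/2+2\eps}M^{1/2}$ for $1\le M\le n$.
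\end{itemize}
By Lemma \ref{l.good}, a uniform up or down tree of any size at most $n$ is good with probability at least $1-e^{-n^c}$. Call a piece $P$ of $t$ good if the tree formed by $P$ and all its descendants is good.

A spectral gap must also control functions supported on very atypical trees. We will therefore reveal $t$ from the root outwards, so that the part moved by a twist is always unexplored, and hence typical.

\smallskip\noindent\textbf{Step 1: the cost of twists.}
The length of an edge $e$ is a linear combination, with bounded coefficients, of the heights of at most six extrema. Write $e\sim P$ if $P$ meets the branch leading to one of them.

Changing $x_u$ translates the extrema in one interval of the contour. An edge of $\tau$ feels this only if exactly one of its endpoints lies in the interval. That endpoint must then be a record, or the first or last extremum of the interval. So if $u$ belongs to a good piece, $\partial_u$ involves at most $Cn^{1/4+2\eps}$ edges. Moreover, each edge is involved for at most six members of an antichain. Let $\Gamma_P$ be defined using only the segments of $P$. By Cauchy--Schwarz,
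\begin{equation}\label{e.twist}
\Gamma_P(\wt{F^L})\le Cn^{1/4+2\eps}\sum_{e\sim P}\Theta_e\qquad\text{if $P$ is good.}
\end{equation}

\smallskip\noindent\textbf{Step 2: the exploration.}
We process pieces recursively, starting with $t$. If the piece $P$ has no node, we reveal its one or two lengths.

Otherwise let $v$ be the node farthest from the root that has more than half of the nodes of $P$ as descendants, itself included. Remove $v$. If there is a stump not descending from $v$, remove also the node at which the branches to $v$ and to the stump separate. This leaves at most five pieces, each with at most half as many nodes. We reveal their classes and their arrangement. We then process each of them completely, always treating a piece before the pieces that descend from it.

There are $O(n)$ steps. At each step the unprocessed pieces are independent and uniform in their classes, and there are $O(\log n)$ of them. Every nonempty class has $\B$-measure between $n^{-C}$ and $n^C$. Indeed, down trees of size $a$ have measure of order $a^{-3/2}$; a piece is obtained by cutting a tree, and each class contains all pieces obtained by inserting at most two down trees of prescribed sizes in a bounded frame. Two facts follow, conditionally on the past $\cF$.
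\begin{itemize}
\item Each possible outcome of a splitting step has probability at least $n^{-C}$.
\item The current piece and its descendants have density at most $n^{C\log n}$ with respect to a uniform tree. So the current piece is good with probability at least $1-e^{-n^{c}}$.
\end{itemize}

\smallskip\noindent\textbf{Step 3: one martingale increment.}
Let $\E F=0$, and consider the Doob martingale of $\wt F$. At a step that splits a piece $P$ with $a_P$ nodes, put $\sigma^2=\E[\wt{F^2}\mid\cF]$ and $L=n^{C_1}\sigma$. We have $|F-F^L|\le F^2/L$. So for $C_1$ large, replacing $F$ by $F^L$ changes the increment by at most $n^{-2}\sigma$.

The function $\Phi=\E[\wt{F^L}\mid\cF,P]$ is admissible on the class of $P$. It satisfies $\Phi^2+\Gamma(\Phi)\le n^{C_2}\sigma^2$. Interpolating between $L^1$ and $L^\infty$ with $p$ close enough to $1$ gives
\[
\|\Gamma(\Phi)\|_p\le n^\eps\|\Gamma(\Phi)\|_1+n^{-4}\sigma^2 .
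\]
Now apply Corollary \ref{c.piece}, the convexity of $\Gamma$, and \eqref{e.twist}. The conditional variance of the increment is at most
\begin{equation}\label{e.inc}
Cn^{1/4+5\eps}(a_P+1)^{1/2}\,\E\Bigl[\one_{P\text{ good}}\sum_{e\sim P}\Theta_e\Bigm|\cF\Bigr]+n^{-2}\sigma^2 .
\end{equation}

If $P$ has no node, use instead the Poincar\'e inequality for the exponential law, and split $\E[\partial_u\wt F\mid\cF,P]$ according to whether $P$ is good. This event does not depend on the lengths in $P$. By Cauchy--Schwarz we get \eqref{e.inc} with the last term replaced by $n^{-2}\E[\sum_e\Theta_e\mid\cF]$.

\smallskip\noindent\textbf{Step 4: summation.}
Fix a branch, extended to a leaf, and consider the good pieces that it meets. They all lie in one good tree, namely the one that starts closest to the root. The pieces with $M\le a_P<2M$ are disjoint. Each of them accounts for subtrees of total size at least $cM$ hanging off the branch. By (b), there are at most $Cn^{1/2+2\eps}M^{-1/2}$ of them. Also by (b), at most $n^{1/2+\eps}$ of the pieces have no node. So for each edge $e$,
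\[
\sum_{P\text{ good},\ e\sim P}(a_P+1)^{1/2}\le Cn^{1/2+2\eps}\log n .
\]
Summing \eqref{e.inc} gives $\Var\wt F\le n^{3/4+8\eps}\,\E\sum_e\Theta_e+Cn^{-1}\E F^2$. By Lemma \ref{l.smooth},
\[
\Var F\le Cn^{3/4+10\eps}\cE(F)+o(1)\Var F .
\]
Lemma \ref{l.leg} concludes the proof. \qed

\section{Local moves and reductions}\label{s.local}

\subsection{Method of proof}
We prove Theorem \ref{th.tree} by contradiction. If it fails, there are arbitrarily large sizes at which the best constant sets a record. A nearly extremal function at such a size is insensitive to the resampling of small sub-blocks. In Section \ref{s.macro} we deduce that it depends only on the macroscopic shape of the tree. In Section \ref{s.wall} we use (G3) to show that it cannot depend on that shape either. The present section gathers the tools.

From now on $\theta>1/2$ is fixed, $q$ is the exponent conjugate to $p$, and $\cN(F):=\|\Gamma(F)\|_p$. Decreasing $p$, we may assume that
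\begin{equation}\label{e.q}
1/q<\theta-1/2 .
\end{equation}
If weights $w_u\ge0$ have sum at most $b$ along every branch, then
\begin{equation}\label{e.anti}
\sum_uw_u(\partial_uF)^2\le b\,\Gamma(F).
\end{equation}
Indeed, for each $y\in[0,b)$ the segments at which the sum from the root first exceeds $y$ form an antichain, and we integrate over $y$.

\subsection{Faces and slides}
Cutting at the peaks divides a tree into \emph{faces}. The faces form a plane tree, the \textbf{shape}, in which we also record the positions of the holes or of the stump. The \emph{degree} of a face is its number of children. Let $\Delta$ be two plus the largest degree.

In a block, a face of degree $d$ has $\binom{2d}d$ combinatorial forms. In a piece, the faces containing the root or the stump have $4^d(d+2)^{O(1)}$ forms. In all cases the forms are the plane binary trees joining the entrance of the face, its children, and its stump and leaf if it has them. The leaf may occupy any position in the cyclic order. Given the shape, the faces are independent. We write
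\[
f:=\E[F\mid\text{shape}].
\]

A \textbf{slide} takes the sibling just before a face and makes it the first child of that face. We also call slides the mirror operation and the inverse operations. Holes can be slid, but nothing slides across a stump. A slide changes the weight of a shape by a bounded factor.

\begin{lemma}\label{l.local}
Let $F$ be admissible on the blocks of size $m$ with $k$ holes, or on a class of pieces of size $m$. Then
\begin{equation}\label{e.Ff}
\E(F-f)^2\le C(m+1)^{1/2+o(1)}\cN(F).
\end{equation}
If the shapes $t,t'$ differ by a slide, then
\begin{equation}\label{e.slide}
(f(t)-f(t'))^2\le\Delta^C\bigl(\E[\Gamma(F)\mid t]+\E[\Gamma(F)\mid t']\bigr).
\end{equation}
For blocks, $\Var F\le C(m,k)\,\cN(F)$ for some finite $C(m,k)$.
\end{lemma}

\begin{proof}
On an orthant with the exponential law,
\[
\Var F\le4\,\E\sum_u(\partial_uF)^2,\qquad \E F-\E[F|_{x_u=0}]=\E\,\partial_uF .
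\]
So the gradient controls the difference between the means on two forms related by (G1) or (G2).

For a fixed position of the leaf, (G1) generates the flip chain on the triangulations of a convex polygon. Its relaxation time is polynomial in the number of sides \cite{MT}. Two neighbouring ends of a face are attached to the same node with probability at least $c$, so (G2) links consecutive positions of the leaf on a fixed fraction of the forms. Hence the variance over one face is at most $\Delta^C\,\E\sum_u(\partial_uF)^2$, the sum being over that face. Now \eqref{e.Ff} follows from Efron--Stein, \eqref{e.anti}, H\"older's inequality and Lemma \ref{l.good}.

For \eqref{e.slide}, suppose that $B$ slides into its next sibling $A$. In $t$, consider the forms in which the up segments leading to $B$ and $A$ start at the same node. Let $x_0$ be the length of the segment before that node. Let $x_1$ and $x_2$ be the lengths just before and just after the peak of $A$.

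Suppose that the segment leading to $B$ has length zero and that $x_2>x_1$. Then (G3) moves $B$ across the peak of $A$. The result has shape $t'$, with $B$ attached to the first node of $A$, and the three lengths become $(x_0+x_1,x_1,x_2-x_1)$. This is a measure-preserving bijection between a fixed fraction of the facets of $t$ and a fixed fraction of those of $t'$. We compare the common mean of $F$ on these sets with $f(t)$ and with $f(t')$, using the estimates above for the two faces involved.

For the last claim it suffices to check that slides connect all shapes. They turn any shape into a star. In a star, a hole passes a childless face by sliding into it on one side and out on the other.
\end{proof}

\subsection{Proof of Corollary \ref{c.piece}, assuming Theorem \ref{th.tree}}
By \eqref{e.Ff} it is enough to bound $\Var f$. Put $\Lambda=\log^2n$. The event $\{\Delta>\Lambda\}$ has superpolynomially small probability, which accounts for the term in $\|F\|_\infty$. On its complement we simplify the shape by $O(\Lambda)$ slides.

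If there is no stump, slide all children of the root face into the first one. If the piece is flat, do this separately on each side of the stump. Otherwise, first slide all children out of the face $v$ that contains the stump. From then on $v$ plays the role of a hole. Then slide all children of the root face into the first child different from $v$, if there is one.

The result is a bounded frame, determined by the class, which carries at most two blocks of prescribed sizes with at most one hole. Theorem \ref{th.tree} bounds the variance on this subfamily. During the procedure only a bounded number of faces change degree, and the sum of their degrees is constant. So every intermediate map is at most $\Lambda^C$-to-one and changes weights by a factor at most $\Lambda^C$. Together with \eqref{e.slide}, this gives the claim. \qed

\subsection{Patterns}\label{ss.pat}
Let $w_k(a)$ be the $\B$-measure of the blocks of size $a$ with $k$ holes. Adding a hole to a face of degree $d$ in all possible ways multiplies its weight by $4d+2$. Hence $(k+1)w_{k+1}(a)=(6a+4k-4)w_k(a)$, and the square-root singularity of $D$ gives
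\begin{equation}\label{e.w}
w_k(a)\sim c_k\,a^{k-3/2}.
\end{equation}
A \emph{context} is a block with one hole; we allow the trivial context of size zero. A context is a concatenation of \emph{beads}, each consisting of one face on the way to the hole together with its other descendants. Beads of size $a$ have measure of order $a^{-3/2}$.

Take a uniform block of size $m$ with $k$ holes, and \emph{mark} $K$ independent uniform faces. A face is \emph{special} if it is marked, or is the last common ancestor of two marks or holes. The plane tree formed by the special faces and the holes is the \textbf{pattern}. Removing the special faces leaves one context for each edge of the pattern, including the root edge. It also leaves some subtrees without marks or holes, which we call \emph{twigs}. A pattern is \emph{generic} if it is binary and its tips are the $K+k$ marks and holes.

The probability of a given pattern, given twigs and given context sizes $(a_i)$ is
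\[
\B(\text{special faces and twigs})\ \frac{\prod_iw_1(a_i)}{m^Kw_k(m)} .
\]
Since $4D<1$, the first factor is summable, and the configurations of total size $a$ contribute $O(a^{-3/2})$. So \eqref{e.w} yields the following as $m\to\infty$.
\begin{itemize}
\item[(LL)] The pattern is asymptotically uniform among generic patterns. The twigs converge in law. The vector $(a_i/m)$ obeys a local limit theorem with the Dirichlet$(\frac12,\dots,\frac12)$ density. These three objects are asymptotically independent, and given them the contexts are independent and uniform.
\end{itemize}

\subsection{Large degrees and many holes}
In this subsection we assume that, for some $\beta\ge1$,
\begin{equation}\label{e.H}
\Var F\le\beta a^\theta\cN(F)\quad\text{for blocks of all sizes $a\le m$ with $k\le3$ holes.}
\end{equation}
To \emph{resample} a sub-block $B$ is to replace it by a uniform block with the same size and number of holes. Write $\Var_B$ for the corresponding conditional variance. A rule that selects sub-blocks is \emph{stable} if a selected sub-block is still selected after it is resampled.

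Suppose that a stable rule selects at most $N$ sub-blocks, each with at most three holes. By \eqref{e.H} and H\"older's inequality,
\begin{equation}\label{e.block}
\E\sum_B\Var_BF\le N\beta\,\bigl\|\max_B|B|^\theta\bigr\|_q\,\cN(F).
\end{equation}
If the rule depends only on the shape, the same bound holds with $\Var_Bf$.

\begin{lemma}\label{l.deg}
Fix $k,K\ge0$ and $\eps_1>0$. Let $\mathcal L$ be the event that some special face has $\Lambda$ consecutive children that are twigs. If $\Lambda$ is a large enough constant, then as $m\to\infty$,
\[
\E[f^2;\mathcal L]\le\eps_1\E f^2+o(\beta m^\theta)\,\cN(F).
\]
\end{lemma}

\begin{proof}
There are boundedly many maximal runs of twigs, so it is enough to treat one. Fix $i\ge0$. Condition on everything in the shape except the twigs that follow the $i$-th one in this run. Condition also on their total size $a$, and on the event that their number $j$ lies in $[1,\Lambda]$. Call $\nu$ the resulting law.

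One of the $j$ twigs has size at least $a/j$, and each extra child multiplies the number of forms by at most $4$. Hence
\[
\nu(j=\Lambda)\le C\Lambda^{5/2}(4D)^\Lambda=C\Lambda^{5/2}(2/3)^\Lambda .
\]
Moreover,
\[
\nu[f^2;j=\Lambda]\le2\Var_\nu f+2\nu(j=\Lambda)\,\nu[f^2].
\]
To bound $\Var_\nu f$, slide the last $j-1$ twigs into the first. All the resulting laws have density at most $C_\Lambda$ with respect to $\nu$. Then apply \eqref{e.H} to the remaining twig.

Now take expectations and sum over $i$. Each tree contributes for at most $\Lambda$ values of $i$, so
\[
\E[f^2;\mathcal L]\le C\Lambda^{7/2}(2/3)^\Lambda\,\E f^2+C_\Lambda\bigl(\|\Delta^C\|_q+\beta\|S^\theta\|_q\bigr)\cN(F),
\]
where $S\le m$ is the total size of the twigs. By (LL), $\|S^\theta\|_q=o(m^\theta)$. By Lemma \ref{l.good}, $\|\Delta^C\|_q=m^{o(1)}$.
\end{proof}

\begin{lemma}\label{l.holes}
For every $k$, the bounds \eqref{e.H} and \eqref{e.block} hold for blocks with $k$ holes, with $\beta$ replaced by $C_k\beta$.
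\end{lemma}

\begin{proof}
We argue by induction on $k\ge4$. It is enough to treat size $m$, and by Lemma \ref{l.local} we may assume that $m$ is large.

Let $I$ be an interval of holes with $2\le|I|\le k-1$. Let $E_I$ be the event that the holes descending from some face are exactly those of $I$. On $E_I$ the block consists of three parts: the subtree $B$ starting at the last such face, the context leading from the first such face to $B$, and the remaining part $A$. Given $A$, or given $B$, the rest is a uniform block with fewer than $k$ holes.

By \eqref{e.w}, the sizes $a=|A|$ and $b=|B|$ have joint weight of order
\[
a^{k-|I|-1}\,(m-a-b+1)^{-1/2}\,b^{|I|-2}.
\]
Given any $b$, we have $a\le m/2$ with probability at least $c$. Given such an $a$, each $b\in[m/8,m/4]$ has probability at least $c/m$. This Doeblin condition bounds the maximal correlation of $A$ and $B$ away from one. Therefore, conditionally on $E_I$,
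\[
\Var F\le C\,\E\Var(F\mid A)+C\,\E\Var(F\mid B)\le C\beta m^\theta\cN(F).
\]
For nested intervals, (LL) gives $\P(E_I\cap E_{I'})\ge c$. Since $k\ge4$, nesting connects all the intervals. So after subtracting a constant from $F$,
\[
\E\Bigl[f^2;\bigcup_IE_I\Bigr]\le C\beta m^\theta\cN(F).
\]

Outside this union, all the holes separate at a single face $v$. By Lemma \ref{l.deg} with $K=0$, we may assume that $v$ has bounded degree, at the price of $\frac12\E f^2+C\beta m^\theta\cN(F)$. If some child of $v$ is a face, slide neighbouring siblings into it until it carries exactly two holes. Otherwise $v$ is not the root face, and we slide its first hole out. In both cases a bounded number of slides brings us into $\bigcup E_I$, by maps of bounded multiplicity. We conclude with \eqref{e.slide} and \eqref{e.Ff}.
\end{proof}

\section{Slow functions are macroscopic}\label{s.macro}

Suppose that Theorem \ref{th.tree} fails. The smallest $\beta=\beta_m\ge1$ satisfying \eqref{e.H} is finite, by Lemma \ref{l.local}, but is unbounded in $m$. So along a sequence $m\to\infty$ and for some fixed $k\le3$, there are admissible functions $F=F_m$ on blocks of size $m$ with $k$ holes such that
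\begin{equation}\label{e.slow}
\E F=0,\qquad\E F^2=1,\qquad\beta m^\theta\cN(F)\le2 .
\end{equation}
All limits below are taken along this sequence. By \eqref{e.Ff},
\begin{equation}\label{e.nolabel}
\|F-f\|_2\to0 .
\end{equation}
We will prove two statements.

\begin{proposition}\label{p.macro}
For every $\eps_1>0$ there are $K$ and uniformly bounded functions $\phi_m$ of the pattern of $K$ marks such that $\limsup\|F-\phi_m\|_2\le\eps_1$.
\end{proposition}

\begin{proposition}\label{p.wall}
For every generic pattern $\sigma$, we have $\E[F\mid\sigma]\to0$.
\end{proposition}

The second gives $\E[F\phi_m]\to0$, which contradicts the first and \eqref{e.slow}. So together they prove Theorem \ref{th.tree}.

\begin{proof}[Proof of Proposition \ref{p.macro}]
The main point is to rule out that $F$ concentrates on a rare set or oscillates rapidly with the sizes of the contexts.

\smallskip\noindent\textbf{Step 1: resampling the contexts.}
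Take $K$ marks and let $B$ range over their contexts. By \eqref{e.H} and duality,
\[
\Var_BF\le\beta|B|^\theta\,\E_B[Y_B\Gamma_B(F)]\quad\text{for some $Y_B\ge0$ with }\E_BY_B^q\le1 .
\]
A branch meets at most $\mathsf h$ contexts, where $\mathsf h$ is the depth of the pattern. By \eqref{e.anti}, H\"older's inequality, \eqref{e.slow} and (LL),
\[
\limsup\E\sum_B\Var_BF\le2\limsup\Bigl(\E\,\mathsf h^q\sum_B(|B|/m)^{\theta q}\Bigr)^{1/q}\le CK^{\frac12+\frac1q-\theta}.
\]
We used that the depth of a uniform binary tree with $K$ tips has $L^q$ norm $O(\sqrt K)$. By \eqref{e.q} we can fix $K$ so that the right side is at most $\eps_1^2$.

Next fix $\Lambda$ so that $\limsup\E[1+f^2;\mathcal L]\le\eps_1^2$, using Lemma \ref{l.deg} and (LL). Let $\cG=\mathcal L^c$. Call \emph{core} the set of special faces, together with the arrangement of contexts and twigs around them. On $\cG$ there are finitely many possible cores. Let $\cA$ consist of the core and the sizes of all contexts and twigs, and put $\gamma=\E[f\mid\cA]$. By \eqref{e.block} and (LL), the twigs contribute $o(1)$ to the Efron--Stein bound. Hence
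\begin{equation}\label{e.gamma}
\limsup\|f-\gamma\one_\cG\|_2\le2\eps_1 .
\end{equation}

\smallskip\noindent\textbf{Step 2: resampling around the core.}
Take $K'$ new marks. Let $\Sigma$ be the set of faces that are special for the new marks and are not in the core. Call \emph{cell} a component of the complement of $\Sigma$ that has at least one hole when viewed as a sub-block. Resample the cells that meet the core, and call the result $t'$. If a new mark lies in the core, let $t'=t$.

We claim that for $K'$ large,
\begin{equation}\label{e.Q}
\limsup\E\bigl[(f(t')-f(t))^2;\cG\bigr]\le\eps_1^2 .
\end{equation}
There is $\ell=\ell(K,\Lambda)$ such that every resampled cell has the following properties.
\begin{itemize}
\item It contains no new mark. It has between $1$ and $\ell$ holes, each leading to a new mark or a true hole.
\item The faces adjacent to it from outside are special for the new marks.
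\item It contains an old mark, or two of its holes lead to old marks or true holes.
\end{itemize}
These properties define a stable rule, provided that old marks inside a sub-block are resampled with it. The rule selects a number of sub-blocks bounded in terms of $K$ and $\ell$ only. Indeed, each selected sub-block contains an old special face and corresponds to a connected set of at most $2\ell$ edges of the new pattern.

Sum over all families of selected sub-blocks that are disjoint and non-adjacent, and use Efron--Stein. The expectation in \eqref{e.Q} is then at most $C(K,\ell)\,\E\sum_B\Var_Bf$. By (LL), $\limsup\|\max_B(|B|/m)^\theta\|_q$ tends to $0$ as $K'\to\infty$. So \eqref{e.block} and Lemma \ref{l.holes} give \eqref{e.Q}.

\smallskip\noindent\textbf{Step 3: the law of $t'$.}
Let $Q_\cA$ be the law of the shape of $t'$ given $\cA$. Consider \emph{any} sequence of values $\cA_m$ in $\cG$ with a fixed core, for which all the sizes divided by $m$ converge. We claim the following.
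\begin{itemize}
\item[(i)] If $\P(S_m)\to0$, then $Q_{\cA_m}(S_m)\to0$.
\item[(ii)] Suppose that the pattern is generic and that the limiting context sizes are positive with sum one. Then, up to $o(1)$ in total variation, $Q_{\cA_m}$ depends only on the pattern and on these limits.
\end{itemize}

With probability $1-o(1)$, the new marks fall in contexts or twigs of positive limiting size. Apply (LL) inside each of these, given the number of new marks that it receives. The tree $t'$ then consists of the faces of $\Sigma$, their twigs, and the cells. The twigs have the same limit law as under $\P$. The cells are independent and uniform given their sizes.

The size of a cell is a sum of sizes of sub-contexts governed by (LL), plus a deterministic term and a tight term. The cells adjacent to one face of $\Sigma$ contain sub-contexts of the same old context or twig, so size can be traded between them. Since the cells are connected through $\Sigma$, the map from sub-context sizes to cell sizes is onto the lattice of vectors with the right sum.

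Consequently the vector of cell sizes also obeys a local limit theorem, in the following sense. Once it is spread uniformly over lattice cells and divided by $m$, it converges in total variation to an absolutely continuous law. This property is not affected by shifts of order $o(m)$, which gives (ii). Under $\P$, the same arrangement of cells has the same description, with a limiting density that is positive by \eqref{e.w}. This gives (i).

\smallskip\noindent\textbf{Step 4: conclusion.}
By (i) and a subsequence argument, there is $L$ such that $Q_\cA(|f|>L)\le1/2$ for all large $m$ and all $\cA$ in $\cG$. Hence $(|\gamma|-L)_+^2\le2Q_\cA[(f-\gamma)^2]$. Combining this with \eqref{e.gamma} and \eqref{e.Q}, we obtain
\[
\limsup\bigl\|f-\one_\cG\,Q_\cA[f^L]\bigr\|_2\le C\eps_1 .
\]
By (ii) and (LL), $Q_\cA[f^L]$ is approximated in $L^2(\cG)$ by a function $\psi_m$, bounded by $L$, of the pattern and of the box of a fixed fine grid that contains $(a_i/m)$. The event $\cG$ is asymptotically independent of these data, so removing $\one_\cG$ costs another $C\eps_1$. Finally, by the law of large numbers, the pattern of sufficiently many additional marks determines this box with probability close to one. We conclude with \eqref{e.nolabel}.
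\end{proof}

\section{Crossing the walls}\label{s.wall}

In this section we prove Proposition \ref{p.wall}.

\subsection{Reduction to one exchange}
In a generic pattern $\sigma$, let $X$ be a hole or a \emph{cherry}, that is, a pair of sibling tips with their parent. Suppose that the next tip in planar order is a mark. Let $\sigma'$ be obtained by exchanging $X$ and this mark. We will prove that
\begin{equation}\label{e.swap}
\E[F\mid\sigma]-\E[F\mid\sigma']\to0 .
\end{equation}

The labels of the marks play no role. These exchanges and their inverses let the holes occupy any positions among the tips. They therefore let a cherry move to any tip, and so they connect all generic patterns. Since $\E F=0$, the proposition follows from \eqref{e.swap}.

In the tree, $X$ corresponds to a hole or to the subtree starting at a special face. Exchanging it with the subtree starting at the marked face sends $\P(\cdot\mid\sigma)$ to $\P(\cdot\mid\sigma')$. We will imitate this exchange by a single application of (G3), after altering the shape only on a small scale.

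\subsection{A probability measure on the wall}
Let $C_0\ge1$ be the absolute constant of Lemma \ref{l.dens} below. Since $\theta>1/2$, we can fix a small $\eta>0$ and then a large $R$ such that
\begin{equation}\label{e.R}
4C_0R^{2+\eta}\le R^{(4-\eta)\theta}.
\end{equation}
Let $A$ be a large constant, and let $0<\delta\ll\kappa\ll1$. Put
\[
H=\lfloor(\delta m)^{1/4}\rfloor,\qquad r_j=HR^{j-J},\qquad M_j=\bigl\lceil AH^4R^{(4-\eta)(j-J)}\bigr\rceil\qquad(0\le j\le J),
\]
where $J$ is chosen so that $2\le r_0<2R$. Write $M=M_J$. Constants $C$ may now depend on $\sigma,R,A,\kappa$, but not on $\delta$. The construction has five steps.

\begin{enumerate}
\item Sample a marked tree from $\P(\cdot\mid\sigma)$. Discard the outcome if the root context has size less than $\kappa m$. Detach $X$, and delete the marked face to be exchanged together with its descendants. In each of the two vacated holes, insert an independent bead with law $\B$ conditioned to have size in $(4M,5M]$. Let $x$ and $x'$ be the holes of these beads.

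\item Let $E$ be the event that the contour from $x$ to $x'$ stays within $H$ of the height of $x$. This part of the contour visits no other hole and avoids the root context. Keep the shape, and resample the faces conditionally on $E$.

\item Choose $h$ uniformly in $[2H,3H]$. Let $y$ be the height of $x$ minus $h$. Let $h'\in[H,4H]$ be the height of $x'$ minus $y$.

Insert at $x$ a down tree $W$ with law $\B(\cdot\mid\min<-h)$, where $\min$ denotes the lowest height. Let $s$ be the \emph{last} time at which the contour of $W$ is at height $y$. For $j<J$, let $T_j$ be the first point on the branch leading to $s$ whose height relative to $x$ is $-\lfloor h\rfloor+r_j$. Let $T_J=x$. We further condition on $|W|\ge c_1M$, and on the part of $W$ beyond $T_j$ having size at most $M_j$ for every $j$.

In the same way insert at $x'$ a tree $W'$, using $h'$ and the \emph{first} time $s'$ at which its contour is at height $y$.

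\item Sample a context $V=V_0b_1V_1\cdots b_JV_J$ with independent factors. Here $V_i$ is a uniform context whose size is uniform in $\{0,\dots,M_i\}$. The factor $b_i$ is a bead conditioned to have size in $(4M_{i-1},5M_{i-1}]$. Let $B$ be $V$ with $X$ placed in its hole.

\item Replace the root context by a uniform context whose size makes the total size, including $B$, equal to $m$.
\end{enumerate}

The extra conditioning in step (3) has probability at least $1/2$ if $A$ is large and $c_1$ is small. This follows from Lemma \ref{l.min}: the $j$-th size bound fails with probability at most $Cr_j^2M_j^{-1/2}\le CA^{-1/2}R^{\eta(j-J)/2}$, with $C$ absolute.

Let $\mu$ and $\mu'$ be the sub-probability laws of the trees obtained by grafting $\hat B$ at $s$ and at $s'$. The contour is strictly above $y$ between these two times. So (G3) gives
\begin{equation}\label{e.equal}
\mu[F]=\mu'[F].
\end{equation}
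We now compare $\mu[F]$ with $\E[F\mid\sigma]$. The mirror argument compares $\mu'[F]$ with $\E[F\mid\sigma']$. It only needs that, given steps (1) and (2), each of $h$ and $h'$ has density at most $1/H$ on $[H,4H]$.

\subsection{A trace estimate}
The measure $\mu$ is singular. We regularize it one scale at a time.

Let $\mu_{-1}$ be obtained by giving the zero segment of $\hat B$ a uniform length in $[0,1]$. The tree then contains a context $WV$ leading from $x$ to $X$. Let $B_j$ be its part from $T_j$ to just before $b_{j+1}$, with $B_J=WV$. This is a context of size at most $4M_j$. Its root may lie inside a down segment, which is harmless because the exponential law is memoryless.

Let $\mu_j$ be obtained from $\mu_{-1}$ by resampling $B_j$. Since the $B_j$ are nested, $\mu_{j+1}$ is obtained from $\mu_j$ by resampling $B_{j+1}$. Let $\nu_j$ be obtained from $\mu_j$ by keeping the shape and resampling, with no conditioning, all the faces outside $WV$.

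As reference probability we take a uniform block of size $m$ with $k$ holes, with $K-1$ uniform marks and an independent integer $\lfloor h\rfloor$ uniform in $[H,4H]$. On this space each $B_j$ is selected by a stable rule.
\begin{itemize}
\item The marks identify the edge of the pattern that ends at $X$.
\item The point $x$ is the end of the last bead of size greater than $4M$ on that edge. We require the rest of the edge to have size at most $4M$.
\item The point $T_j$ is then a first hitting point along that edge.
\item For $j<J$, the context $B_j$ ends just before the next bead of size greater than $4M_j$. We require $|B_j|\le4M_j$.
\end{itemize}

\begin{lemma}\label{l.dens}
For $-1\le j\le J$, the density of $\nu_j$ with respect to the reference probability is at most
\[
\rho_j:=C\,(C_0R^{2+\eta})^{J-j}.
\]
If we also discard the outcomes with $\P(E\mid\textup{shape})<c_2$, then the density of $\mu_j$ is at most $\rho_j/c_2$.
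\end{lemma}

\begin{proof}
We first bound the density of $WV$ with respect to $\B$, given $\lfloor h\rfloor$. Let $j\ge0$. There are three factors.
\begin{itemize}
\item By Lemma \ref{l.min}, the part of $W$ outside $B_j$ has density at most $C(H/r_j)^2$.
\item Thanks to $V_j$, each value of $|B_j|$ has conditional probability at most $1/M_j$. By \eqref{e.w}, $B_j$ has density at most $CM_j^{-1/2}$.
\item For $i>j$, the factor $b_iV_i$ has density at most $C_0(M_{i-1}/M_i)^{1/2}$, where $C_0$ is absolute.
\end{itemize}
The decomposition into these factors is unique. So $WV$ has density at most $C(C_0R^2)^{J-j}M^{-1/2}$.

For $j=-1$, the fractional part of $h$ and the new uniform length parametrize the two extra lengths created by the graft, with Jacobian one. So the pair $(W,V)$ has density at most $CH^2C_0^JM^{-1/2}$. Given $WV$, there are at most $4M_0\le CR^{\eta J}$ possible junctions between $W$ and $V$. In all cases, then, $WV$ has density at most $\rho_jM^{-1/2}$.

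The two beads of step (1) and the tree $W'$ each have density at most $CM^{1/2}$. For the remaining part, sum over the deleted subtree and the old root context. The old and new root contexts both have size at least $\kappa m/2$. So under $\nu_j$ this part has density at most $C/(m^Kw_k(m))$, with respect to $\B$ and the counting measure on marks. Multiplying, each possible position of $x'$ contributes at most $C\rho_jM/m$ to the density with respect to the reference probability.

The subtrees starting at the possible positions of $x'$ have sizes in $[c_1M,M]$, and each is preceded by a bead of size greater than $4M$. They are therefore disjoint, and there are at most $m/(c_1M)$ of them. This proves the bound for $\nu_j$. For $\mu_j$, the only change is the conditioning on $E$.
\end{proof}

In particular, $\nu_J$ has density at most $C$. By Lemma \ref{l.ball} we can choose $c_2=c_2(\delta)>0$ such that, for large $m$, the additional discarded outcomes have probability at most $\delta$. From now on they are discarded. This preserves \eqref{e.equal}.

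By Cauchy--Schwarz, \eqref{e.block}, \eqref{e.slow} and \eqref{e.R},
\begin{equation}\label{e.trace}
\bigl(\nu_j[F]-\nu_{j+1}[F]\bigr)^2\le\rho_j\,\E\Var_{B_{j+1}}F\le C\rho_j\Bigl(\frac{M_{j+1}}m\Bigr)^\theta\le C\delta^\theta4^{j-J}.
\end{equation}
Here the variance is taken to be zero when no sub-block is selected. The same bound holds for the $\mu_j$, with an extra factor $1/c_2$. Finally, integrating the derivative along the zero segment,
\begin{equation}\label{e.bottom}
\bigl(\mu[F]-\mu_{-1}[F]\bigr)^2\le\mu_{-1}[\Gamma(F)]\le2c_2^{-1}\rho_{-1}m^{-\theta}\le Cc_2^{-1}4^{-J}.
\end{equation}

\subsection{Proof of \eqref{e.swap}}
The factor $1/c_2$ is too large to be used at the coarsest scales, so we switch from $\mu_j$ to $\nu_j$ on the way. Fix $i\ge1$ and let $j=J-i$. By \eqref{e.trace} and \eqref{e.bottom},
\[
|\mu[F]-\mu_j[F]|\le Cc_2^{-1/2}2^{-i},\qquad|\nu_j[F]-\nu_J[F]|\le C\delta^{\theta/2}.
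\]
The measures $\mu_j$ and $\nu_j$ give the same law to the shape, and their densities stay bounded as $m\to\infty$. So $\mu_j[F]-\nu_j[F]\to0$, by \eqref{e.nolabel}. Letting $i\to\infty$, we obtain
\begin{equation}\label{e.munu}
\limsup|\mu[F]-\nu_J[F]|\le C\delta^{\theta/2}.
\end{equation}

Let $\Phi$ be the average over its marks of the function $\phi_m$ from Proposition \ref{p.macro}. Then $\limsup\|F-\Phi\|_2\le\eps_1$. Hence
\[
\limsup|\nu_J[F-\Phi]|\le C\eps_1\qquad\text{uniformly in }\delta .
\]

A sample of $\nu_J$ differs from the tree of step (1) in two ways. Its shape is altered on $O(\delta m)$ faces with high probability, and its root context is replaced by a uniform one of slightly different size. Let $S_\kappa$ be the event that the root context has size at least $\kappa m$. By (LL), the pattern of a fixed number of fresh marks has nearly the same law under $\nu_J$ and under $\P(\,\cdot\cap S_\kappa\mid\sigma)$. Thus
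\[
\lim_{\delta\to0}\limsup\bigl|\nu_J[\Phi]-\E[\Phi;S_\kappa\mid\sigma]\bigr|=0 .
\]

Combine these estimates with \eqref{e.equal}, \eqref{e.munu} and their mirror versions. Let $\delta\to0$ and then $\eps_1\to0$. This gives $\E[F;S_\kappa\mid\sigma]-\E[F;S_\kappa\mid\sigma']\to0$. Since $\E F^2=1$, letting $\kappa\to0$ proves \eqref{e.swap}. The proofs of Theorems \ref{th.tree} and \ref{th.main} are now complete. \qed

\section{Comparison with polygons and with continuum dynamics}

We end with two comparisons and a question.
\begin{itemize}
\item Flips of a convex polygon are rotations of a binary tree, and they are the analogue of (G1). On the sphere there is also (G3), because points that are far apart in the tree can be neighbours in the map. This is the rule that brings the exponent below the value $2$ obtained for polygons in \cite{AFST}.
\item A random walk on a planar map of size $n$ is expected to need about $n$ steps to move macroscopically; see \cite{OAI2} for tree-weighted maps. One might hope that the flip walk converges, on the time scale of $n$ flips per edge, to a diffusion such as those of \cite{Gar,DuS}. Corollary \ref{c.dec} rules this out. On any time scale $n^\alpha$ with $\alpha>3/4$, the surfaces at two distinct times are asymptotically independent.
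\end{itemize}

\begin{question}
We do not claim that $7/4$ is optimal. What is the true exponent of $t_{\mathrm{rel}}(n)$? On that time scale, does the flip walk converge to a diffusion on $\sqrt{8/3}$-Liouville quantum gravity spheres?
\end{question}

\appendix
\section{Estimates on random trees}\label{a.est}

Along a branch, passing from one segment to the next has weight $2U$ if the type is unchanged. It has weight $2D$ from down to up, and weight $1$ from up to down. By \eqref{e.crit}, $2D=(1-2U)^2$. So these weights are conjugate to the transitions of a symmetric two-state Markov chain.

This gives a \emph{spine description}. Up to a bounded factor, the $\B$-measure of trees with a distinguished segment of generation $i$ is the law of $i$ steps of this chain, with exponential lengths and independent side trees. At least every second step carries a side tree, whose size exceeds $a$ with probability of order $a^{-1/2}$.

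\begin{lemma}\label{l.good}
A uniform up or down tree of size at most $n$ is good with probability at least $1-e^{-n^c}$ for large $n$. For uniform blocks or pieces of size $m$, the number of segments on the longest branch has all its $L^r$ norms at most $m^{1/2+o(1)}$, and $\P(\Delta>d)\le C(m+1)^Ce^{-cd}$.
\end{lemma}

\begin{proof}
Conditioning on the size or the class, and union bounds over branches, cost only polynomial factors. Degrees have exponential tails because $4D<1$.

In the spine description, the side trees along $i$ steps have total size at most $n$ with probability at most $Ce^{-ci/\sqrt n}$. This bounds the length of branches. For $i\le n^{1/2+\eps}$, Bernstein's inequality gives the rest of (b), since $\E\min(s,M)\le CM^{1/2}$. The height along the spine is centred, so it also shows that all heights are at most $n^{1/4+\eps}$ in absolute value.

For (a), note that the records seen from one end of an interval lie on a single geodesic of the encoded map. (For an up tree, first attach it to a node carrying a leaf.) By Lemma \ref{l.bij} the edge lengths are independent exponentials. A cubic graph has at most $Cn2^j$ simple paths with $j$ edges. So with the required probability, all those with $j\ge n^\eps$ have length at least $cj$. The bound on heights now gives (a).
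\end{proof}

\begin{lemma}\label{l.min}
For down trees, let $d(r)=\B(\min<-r)$.
\begin{enumerate}
\item We have $c(1+r)^{-2}\le d(r)\le C(1+r)^{-2}$.
\item Under $\B(\cdot\mid\min<-h)$, consider the branch leading to the first, or to the last, visit of the contour to $-h$. For $0<r<h$, let $T$ be its first point at height $-h+r$. The part beyond $T$ has law $\B(\cdot\mid\min<-r)$. The rest has density at most $d(r)/d(h)$ with respect to $\B$.
\item Under the same law, $|t|/h^4$ is bounded away from zero in probability as $h\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $u(r)$ be the same quantity for up trees, and let $s=1/\sqrt3$. Decomposing along the first segment and using \eqref{e.crit} gives
\[
u'=su+u^2-d,\qquad d'=u/3-sd-2du .
\]
Hence $u''=3su^2+2u^3$. Both $u$ and $u'$ vanish at infinity, so $(u')^2=2su^3+u^4$. Therefore $u(r)=2s/(s^2(r+r_*)^2-1)$ for some $r_*>1/s$. The claim follows from $d=su+u^2-u'$.

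(2) The point $T$ lies on a down segment, so $\B$ factorizes there. The part beyond $T$ can be replaced by any down tree with $\min<-r$ without changing $T$.

(3) Take $r=h/2$ in (2). The remaining part has bounded density with respect to the spine description stopped on hitting $-h/2$. That spine needs order $h^2$ steps, and its side trees then have total size at least of order $h^4$.
\end{proof}

\begin{lemma}\label{l.ball}
Fix $k\ge0$ and $a,\eps_1>0$. There is $c>0$ such that the following holds for a uniform block of large size $m$ with $k$ holes. With probability at least $1-\eps_1$,
\[
\P\bigl(\text{all heights lie in }[-am^{1/4},am^{1/4}]\bigm|\textup{shape}\bigr)\ge c .
\]
\end{lemma}

\begin{proof}
By \eqref{e.w}, filling the holes with childless faces gives a law with bounded density with respect to a uniform down tree. So we may assume $k=0$.

The shape is then a critical Galton--Watson tree conditioned on its size. Its offspring law is proportional to $\binom{2d}d6^{-d}$. Around a face, the differences between successive peak heights are independent symmetric Laplace variables conditioned to sum to zero. Each valley lies an independent standard exponential distance below the lower of the two adjacent peaks. So it is enough to control the peaks.

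We use the invariance principle for spatial Galton--Watson trees \cite{Mie08}. It applies to critical offspring laws with an exponential moment, and to centred displacements whose moments of order $9$ grow polynomially with the degree. It implies that the peak heights, listed in depth-first order and divided by $m^{1/4}$, are tight in $C[0,1]$.

Hence there are finitely many balls of radius $a/2$ in $C[0,1]$, say $N$, with the following property. For a set of shapes of probability at least $1-\eps_1$, one of these balls has conditional probability at least $1/(2N)$. Given the shape, the law of the peak heights is symmetric and log-concave. By Anderson's inequality \cite{And}, a centred ball has at least the probability of any of its translates.
\end{proof}

\end{document}
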